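\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{On sets defining few directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a set of $n$ points in the real plane whose connecting lines have at most $n+K$ directions, where $K\geqslant 1$. We prove that either all but $O(K)$ points of $S$ are collinear, or the whole of $S$ lies on two lines, on three equally spaced parallel lines, or among the vertices and centre of an affinely regular polygon. There is no restriction on $K$ and no general position hypothesis. If $n$ is large and $K\leqslant c\sqrt n$ then the first alternative can be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Ball \cite{Ball}, building on Green and Tao \cite{GT}, describes the sets in space which span few ordinary planes. The method has three steps. A count in the dual arrangement is nearly tight, so there are few bad edges. Around a segment of good edges the arrangement is a grid. Finally, a theorem of Cayley--Bacharach type carries one algebraic curve along the segment. Here we use this method to solve the stability problem for directions.

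A set {\em defines} a direction if two of its points span a line with that direction. Scott \cite{Scott} conjectured, and Ungar \cite{Ungar} proved, that $n$ non-collinear points define at least $2\lfloor n/2\rfloor$ directions. Jamison and Hill \cite{JH} catalogued examples with $n-1$ directions, and Jamison \cite{J84} studied their structure. Fern\'andez-Merchant and H\"am\"al\"ainen \cite{FH} classified the centrally symmetric extremal sets in which every line with three or more points passes through the centre.

Less is known above the minimum. If no three points are collinear, then sets with $n$ directions were determined by Jamison \cite{J86} and sets with $n+1$ directions by Pilatte \cite{Pilatte}; Makhul and Pinchasi \cite{MP} extended these results. Elekes \cite{E3} studied sets with $O(n)$ directions which have many points on a line. For arbitrary sets, as is noted in \cite{Pilatte}, no classification was known even with $n$ directions. We prove the following theorems.

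\begin{theorem}\label{main}
There is a constant $C$ with the following property. Let $S$ be a set of $n$ points in ${\mathbb R}^2$ defining at most $n+K$ directions, where $K\geqslant1$. Then one of the following holds:
\begin{enumerate}
\item[(i)] Every point of $S$ is a vertex or the centre of one affinely regular polygon, which has at most $n+K$ vertices.
\item[(ii)] $S$ is contained in two lines or in three equally spaced parallel lines.
\item[(iii)] All but at most $CK$ points of $S$ are collinear.
\end{enumerate}
\end{theorem}

The theorem has content for $K$ up to a constant multiple of $n$, and there are no exceptional points in (i) and (ii). For smaller $K$ the third case disappears.

\begin{theorem}\label{detailed}
There is a constant $c>0$ such that, if $1\leqslant K\leqslant c\sqrt n$ in Theorem~\ref{main}, then {\rm (i)} or {\rm (ii)} holds.
\end{theorem}

In case (ii), counting directions is a one-dimensional problem about sumsets. We do not list its solutions, and we do not compute $C$.

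Ungar's count takes the place of the count from Euler's formula in \cite{Ball}. It leads to a grid tiled by squares of various sizes. Chasles' theorem deals with unit squares, and we show that any other tiling is periodic. The local structure is then carried from a bounded scale up to the scale $n$.

\section{The polygon, the cross and the three columns}

A regular $m$-gon defines $m$ directions. If $m$ is even, adding its centre creates no more.

For $r>1$, the set
$$
\{(0,0)\}\cup\{(\pm r^i,0) \mid 1\leqslant i\leqslant a\}\cup\{(0,\pm r^j) \mid 1\leqslant j\leqslant b\}
$$
has $2a+2b+1$ points and defines $2a+2b$ directions. Its part in the closed positive quadrant defines as many directions as it has points. So do two arithmetic progressions on parallel lines with the same difference.

For $k\geqslant1$, the set
$$
\{(\pm1,i) \mid |i|\leqslant k\}\cup\{(0,j/2) \mid |j|\leqslant l\}
$$
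has $4k+2l+3$ points and defines $4k+2l+2$ directions. The centrally symmetric examples are from \cite{JH}.

A point $q=(a,b)$, $a\neq 0$, sees the point $(0,y)$ with slope
\begin{equation}\label{proj}
g_q(y)=(b-y)/a.
\end{equation}
Points are collinear if and only if the graphs of their maps are concurrent or parallel. The affine group of the line is amenable. So, given finitely many points $q$ and $\epsilon>0$, there are arbitrarily large sets $X$ with $|\bigcup g_q(X)|\leqslant(1+\epsilon)|X|$. Hence (iii) is needed when $K$ is proportional to $n$.

Finally, the infinite set $\{\pm1,\pm2\}\times{\mathbb Z}$ has slopes $\frac13{\mathbb Z}\cup\frac14{\mathbb Z}$. There are six of these per unit interval, and a line turning about the origin passes six points in the same interval. Locally this set is as efficient as the previous ones, so sets of its kind have to be excluded by a global argument.

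\section{Extending Ungar's count}

Until the end of Section~\ref{mainsec}, $S$ runs through a sequence of non-collinear sets with $n\to\infty$ points and $m\leqslant n+o(n)$ directions. Asymptotic notation refers to this sequence, and we pass to subsequences without comment. The letters $c$ and $C$ denote positive constants which may change from line to line. We write $D(X,Y)$ for the set of directions joining a point of $X$ to a different point of $Y$.

Following Goodman and Pollack \cite{GP}, order the points by the value of $x\sin\theta-y\cos\theta$ and let $\theta$ increase. For $|\theta|<\pi/2$, this is the order of the dual lines $z=xs-y$ at $s=\tan\theta$. If $n$ is odd we leave one point out of these orders, so we may treat $n$ as even.

Number consecutively the values of $\theta$ which are directions of $S$, and call these integers {\em times}. A half-turn has $m$ times. At each time some disjoint {\em blocks} of consecutive points are reversed, a block being the set of points on a line. A block has fewer than $m$ points, since $S$ is not collinear. The {\em rank} of a point in a block is its place counted from the nearer end, starting from $1$.

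The gaps between consecutive positions are {\em barriers}, numbered so that the {\em middle} barrier is $0$. The {\em order} of a block at a barrier is the smaller of its numbers of points on the two sides. A block at time $T$ of order $e$ has the {\em interval} $(T-e,T+e]$ at this barrier. The first lemma is Ungar's argument.

\begin{lemma}\label{ungar}
\begin{enumerate}
\item[(i)] A point of rank $\rho$ in a block at time $T$ is in no other block at a time $t$ with $|t-T|<\rho$.
\item[(ii)] If blocks at times $T<T'$ each contain a position next to a barrier, and have orders $e,e'\geqslant0$ there, then $T'-T\geqslant e+e'$.
\item[(iii)] The intervals at the barrier $u$ are disjoint, and they miss at most $2m-2n+4|u|$ times in a full turn.
\end{enumerate}
\end{lemma}

\begin{proof}
Two points of a block do not share another block within a half-turn. So each subsequent time can disturb only the two ends of the undisturbed part of the block, and likewise going backwards. This proves (i).

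If $e>0$ then the two points next to the barrier have rank at least $e$. This gives (ii) when $e$ or $e'$ is zero. Otherwise, either some block reaches these positions at an intermediate time, which must lie in $[T+e,T'-e']$, or the two blocks share two points and $T'-T\geqslant m>e+e'$.

A block of order $e$ moves $2e$ points across the barrier. A half-turn reverses the order, so all but at most $2|u|$ points cross the barrier $u$ at least twice in a full turn. This proves (iii).
\end{proof}

We say that the point in (i) is {\em idle} at those times $t\neq T$.

Consider a block at time $T$ of order $e$ at the middle. For $1\leqslant\rho\leqslant e$, we {\em attach} its two points of rank $\rho$ to each of the times $T-\rho+1$ and $T+\rho$. A point is {\em regular} if it crosses the middle exactly once in each half-turn. By the count above, all but $o(n)$ times in a half-turn have two regular points attached.

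For an interval of times $I$, let $A(I)$ and $B(I)$ be the sets of regular points attached to times in $I$ which cross upwards and downwards respectively.

\begin{lemma}\label{window}
Suppose that at most $(1-\gamma)n$ points of $S$ are collinear and that $|I|\leqslant\gamma n/2$. Then every direction in $D(A(I),B(I))$ occurs at a time in $I$, except perhaps the directions of the first and last blocks whose middle intervals meet $I$.
\end{lemma}

\begin{proof}
Let $a\in A(I)$ and $b\in B(I)$ cross the middle at times $T_a$ and $T_b$, say with $T_a\leqslant T_b$. Then $T_b-T_a\leqslant|I|+(1-\gamma)n<m$. By regularity, $a$ is below $b$ just before $T_a$ and above $b$ just after $T_b$. So they share a block at a time in $[T_a,T_b]$. If $T_a$ precedes $I$ then $a$ is idle after $T_a$ until the time in $I$ to which it is attached. The same applies to $b$ at the other end.
\end{proof}

\section{The square grid}

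A {\em box} is a range of times together with a range of barriers. It is {\em tight} if, at each of its barriers, the intervals cover all of its times.

\begin{lemma}\label{wait}
Let $V$ and $V'$ be consecutive blocks containing a point $p$, at times $T<T'$, inside a tight box. Then $p$ rises in both, falls in both or is fixed by both. If it moves, and has ranks $\rho$ and $\rho'$, then
$$
T'-T=\rho+\rho'-1.
$$
\end{lemma}

\begin{proof}
Let $V$ have $a$ positions above and $b$ positions below the position which $p$ occupies between $T$ and $T'$. Define $a',b'$ likewise. No block straddles either barrier next to $p$ in the meantime. By tightness, Lemma~\ref{ungar}(ii) is an equality at both barriers, so
$$
T'-T=\min(a,b+1)+\min(a',b'+1)=\min(a+1,b)+\min(a'+1,b').
$$
Subtracting gives $\operatorname{sign}(a-b)=-\operatorname{sign}(a'-b')$, which is the first assertion. If, say, $a<b$ then $\rho=a+1$, $\rho'=b'+1$ and $T'-T=a+b'+1$.
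\end{proof}

Thus a point passing through a tight box is {\em rising}, {\em falling} or {\em stationary}. No two stationary points are adjacent. Delete them and renumber the barriers. A block now has $d$ rising and $d$ falling points, for some $d$. If it has time $T$ and is centred on the barrier $u_0$, draw it as the square $|t-T|+|u-u_0|\leqslant d$.

By Lemma~\ref{wait}, successive squares in the strip between two adjacent barriers meet in a segment. Label this segment with the point occupying that position. Away from its boundary, the box is therefore tiled by the squares.

Turning the picture through $45$ degrees gives what we call a {\em grid}. Its {\em cells} are pairs of integers $(k,l)$, in row $k$ and column $l$, with time $k+l$ and height $l-k$ up to additive constants. The cells are partitioned into $d\times d$ {\em tiles}. Rising points travel along the rows and falling points along the columns, and each tile reverses the order of its $d$ rising labels and of its $d$ falling labels. The labels of a tile span its {\em line}, whose direction is given by the time of the centre of the tile. In a box shorter than a half-turn, distinct tiles have distinct lines.

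We recall Chasles' theorem, see \cite{Ball,GT}: if two triples of lines meet in nine distinct points, then every cubic through eight of the points contains the ninth. We also recall that the affine points of an irreducible conic form a group, in which two chords $pq$ and $p'q'$ are parallel if and only if $p\oplus q=p'\oplus q'$. The group is ${\mathbb R}/{\mathbb Z}$ for an ellipse, ${\mathbb R}$ for a parabola and ${\mathbb R}^*$ for a hyperbola.

\begin{lemma}\label{chasles}
Suppose that every cell of a rectangle, with at least three rows and three columns, is a tile. Let $a_k$ and $b_l$ be its row and column labels. Then either all the labels lie on an irreducible conic, or the $a_k$ lie on one line and the $b_l$ on another. In both cases the chord $b_ib_j$ has a direction depending only on $i+j$.
\end{lemma}

\begin{proof}
The line $a_kb_l$ contains no other label. The triples $\{a_1b_2,a_2b_3,a_3b_1\}$ and $\{a_2b_1,a_3b_2,a_1b_3\}$ meet in six labels and three points at infinity. Apply Chasles' theorem to the union of the line at infinity and a conic through five of the labels. It shows that all six lie on a conic.

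Adjacent $3\times3$ squares share five labels, no four collinear, so they give the same conic. If it is a line pair, then one line contains three labels, all of the same kind, and the stated division follows. If it is irreducible then $a_1\oplus b_{l+1}=a_2\oplus b_l$, so the $b_l$ form an arithmetic progression.
\end{proof}

\begin{lemma}\label{size}
A $d\times d$ tile has $d\leqslant14$, provided that all cells within distance $10$ of it belong to the grid.
\end{lemma}

\begin{proof}
Suppose that $V$ has rows $1,\ldots,d$, with $d\geqslant15$, and last column $0$. No other tile has two labels of $V$. By induction on $l\leqslant6$, the cell $(k,l)$ is therefore a tile, with a row label $a_k$ from $V$, whenever $1\leqslant l<k\leqslant d-l$. By Lemma~\ref{chasles}, applied to the rows $7,8,9$, the column labels $b_1,\ldots,b_6$ are collinear.

We shall find a tile, with last row at most $1$, which has two of the $b_l$ as labels. By symmetry there is another with first row at least $d$. These two tiles have the same line, which is a contradiction.

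Suppose that some cell $(k,l)$ with $1\leqslant k\leqslant6$ and $1\leqslant l\leqslant5$ lies in a larger tile $Q$, and take $l$ minimal. Since $Q$ has at most one label of $V$, its last row is $1$. For the same reason, the cells in rows $2,\ldots,7$ of column $l$, and then of column $l+1$, are tiles. So $Q$ has the labels $b_l$ and $b_{l+1}$.

Otherwise all these cells are tiles. If one of $(0,2),(0,3),(0,4)$ lies in a larger tile then we are done. If not, Lemma~\ref{chasles} puts their row label $a_0$ on the line of $V$. Whether or not $(0,1)$ is a tile, $a_0$ is a label of the tile containing $(0,0)$. That tile also shares a column label with $V$, so it has the same line as $V$, which is impossible.
\end{proof}

Call a time $\tau$ {\em $R$-good} if the box of radius $R$ about $\tau$ and the middle barrier is tight, every block with an interval meeting this box has at most $29$ points, and only regular points are attached to its times. Call a block {\em $R$-large} if its order at the middle is at least $R$.

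\begin{lemma}\label{good}
There is an $R\to\infty$ such that all but $o(n)$ times in a half-turn are $R$-good or lie in the middle interval of an $R$-large block.
\end{lemma}

\begin{proof}
It suffices to prove this for fixed $R$. Ignore the times in the middle intervals of $R$-large blocks. Fix $r\geqslant R$ and a constant $N$ much larger than $r$.

A block with more than $N$ points which straddles a barrier $|u|\leqslant r$ has order at least $N/8$ at one of the barriers $\pm\lfloor N/4\rfloor$. So there are $O(n/N)$ such blocks in a half-turn. Their orders at the barriers $|u|\leqslant r$ exceed their orders at the middle by at most $r$. Hence, apart from $O(rn/N)$ times, none of their intervals meets the box of radius $r$. By Lemma~\ref{ungar}(iii), apart from $o(n)$ further times, the box of radius $r+2N$ is tight and only regular points are attached to its times.

Apply this with $(r,N)=(R,N_1)$ and with $(r,N)=(10N_1,N_2)$. For the remaining times, Lemma~\ref{size} applies to every tile meeting the box of radius $R$. The proportion of times excluded is arbitrarily small if $N_1$, and then $N_2$, is large.
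\end{proof}

We fix this $R$ and drop it from the notation. A time is {\em exceptional} if it is excluded in Lemma~\ref{good} or does not have two regular points attached. By the Hardy--Littlewood maximal inequality, all but $o(n)$ times $\tau$ in a half-turn are {\em typical}, meaning that the proportion of exceptional times in $[\tau-L,\tau+L]$ is $o(1)$, uniformly in $L\geqslant0$.

\section{The local structure theorem}

A {\em column system} $\Lambda=A\cup B$ is a set with the following properties.
\begin{itemize}
\item Each of $A$ and $B$ is the union of $\sigma$ orbits of one translation, which we take to be vertical.
\item Its sweep through the non-vertical directions is a grid filling the plane and satisfying Lemma~\ref{wait}, with $A$ rising and $B$ falling.
\item Each orbit is invariant under one shear $(x,y)\mapsto(x,y+\beta x+\kappa)$, with $\beta\neq0$.
\end{itemize}
Its set of slopes $D(\Lambda)=D(A,B)$ is then a finite union of cosets of $\beta{\mathbb Z}$.

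We say that $\Lambda$ is {\em normalised} if the translation has length one and the $x$-coordinates of the $2\sigma$ orbits have mean zero. The position of a point $(s,z)$ among the dual lines is then $2\sigma z+O(1)$. Hence each barrier stays at a constant height, up to $O(1)$, and $x>0$ on $A$ and $x<0$ on $B$.

\begin{theorem}\label{local}{\rm (Local structure theorem)}
Let $\tau$ be good and let $I=[\tau-cR,\tau+cR]$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $A(I)\cup B(I)$ lies on an irreducible conic.
\item[(b)] There are non-parallel lines $\ell$ and $\ell'$ which meet $A(I')$ and $B(I')$ respectively, for every subinterval $I'$ of $I$ of length $C$.
\item[(c)] Within distance $cR$ of $\tau$ and the middle, the grid is part of the grid of a column system, taken from a fixed finite list up to affine maps.
\end{enumerate}
\end{theorem}

\begin{proof}
We measure distance by $|k|+|l|$, and keep away from the boundary of the grid by a large constant margin. In crossing a $d\times d$ tile, a rising point advances $d$ columns and changes its row by at most $d-1\leqslant\frac{13}{14}d$. Following it towards column $0$ gives the following fact.

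\smallskip
$(*)$ Fix $w$ and let $r$ be large. If $|k|+|l|\leqslant r+1$ and $|k|\leqslant|l|$, then every rising point which passes within distance $w$ of $(k,l)$ enters the ball of radius $r$ about the origin within distance $O_w(1)$ of $(k,l)$. If $|l|\leqslant|k|$ then the same holds for falling points.
\smallskip

Let $r$ be a large constant.

Claim 1. If every cell in some ball of radius $r$ is a tile, then every cell is a tile.

It is enough to pass from radius $r$ to radius $r+1$, since we can then move the centre. Suppose that a larger tile, at time $T$, contains $(k,l)$ with $|k|+|l|=r+1$. By symmetry, $|l|\leqslant|k|$. By $(*)$, two of its falling labels are column labels $b_i,b_j$ of the ball, with $i<j$ and $i,j=l+O(1)$.

By Lemma~\ref{chasles}, $b_{i-v}$ and $b_{j+v}$ share a block at time $T$, for each $1\leqslant v\leqslant r/10$. At time $i$ they are on opposite sides of $b_i$. So one of these two falling points shares a tile with $b_i$ between the times $i$ and $T$. In this period $b_i$ passes through only $O(1)$ tiles outside the ball, which is a contradiction for $r$ large.

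Claim 2. Suppose that two grids have the same direction at each time, and the same tiles and labels on a ball of radius $r$. Then they agree everywhere.

Again we pass to radius $r+1$, near a cell with $|k|\leqslant|l|$, say. Let $a$ be a rising point passing near this cell in the first grid, and follow it into the ball, which takes a bounded time. By $(*)$, with a larger $w$, every rising point which shares a tile with $a$ in either grid, during this period or within $30$ times of it, is a rising point of both grids.

Hence the tiles on $a$ with $d\geqslant2$ have the same times and sizes in both grids, and $a$ has the same ranks in them. Lemma~\ref{wait} then determines the times of the unit tiles on $a$. So $a$ follows the same path in both grids, through tiles with the same lines. Thus the tiles near our cell agree, and so do their lines. A falling label is the intersection of the lines of two successive tiles, so these labels agree too.

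Claim 3. Either (a) or (b) holds, or there are a translation $h$ and an integer $1\leqslant\sigma\leqslant C$ such that the shift $(k,l)\mapsto(k-\sigma,l+\sigma)$ preserves the tiling and acts on the labels as $h$.

If all cells are tiles, apply Lemma~\ref{chasles}. When it gives two parallel lines, we have $a_k-a_{k+1}=b_{l+1}-b_l$ for all $k$ and $l$, and we take $\sigma=1$.

Otherwise, by Claim 1, every ball of radius $r$ meets a larger tile. By the pigeon-hole principle, there are two such tiles $V$ and $V'$, at the same time and a bounded distance apart, around which the tilings are the same to a radius much greater than $r$. Their lines are parallel. So there is a homothety or translation $h$, of positive ratio, taking two rising labels $a_1,a_2$ of $V$ to the corresponding labels of $V'$.

Since $h$ preserves directions, it takes the line of each tile on $a_1$ or $a_2$ to the line of the corresponding tile. A falling point near $V$, and not in $V$, meets $a_1$ and $a_2$ in different tiles. So it too is taken to the corresponding label. Each rising point near $V$ lies on two tiles containing such falling points, so the same is true of it. It then holds for the falling labels of $V$ as well. By Claim 2, the shift from $V$ to $V'$ acts as $h$ throughout.

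There are $\sigma$ rising and $\sigma$ falling orbits of labels, and each crosses the middle at bounded intervals. If $h$ is not a translation, then a rising orbit and a falling orbit lie on distinct lines through its centre, and we have (b).

Claim 4. If $h$ is a translation then (c) holds.

Take $h$ to be vertical. The points $p$ and $h(p)$ never change order, so the vertical direction is not passed. Let $\Lambda$ be the union of the full orbits of the labels. Take a rising orbit with $x$ maximal and a falling orbit with $x$ minimal. Their points always have rank one, and so lie in a tile at every time.

By the pigeon-hole principle, there are two tiles $V$ and $V'$ in which these orbits meet, at times $T<T'\leqslant T+C$, around which the tilings are the same to a large radius, with corresponding labels in the same orbits. Let $f$ and $g$ be the labels of $V$ in the two chosen orbits. Choose $\phi(x,y)=(x,\alpha y+\beta x+\kappa)$ taking the line of $V$ to the line of $V'$, and the direction at $T+1$ to the direction at $T'+1$.

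Call a label, a tile or a time {\em matched} if $\phi$ takes the point, line or direction to the corresponding one. The labels and the time of a matched tile are matched. A tile is matched if it has two matched labels, or a matched label and a matched time.

Suppose that the times $T,\ldots,t-1$ are matched, where $t\geqslant T+2$. Then so are the tiles on $f$ and $g$ at these times, and hence all the points between $f$ and $g$ just after time $t-1$. Let $b$ be the lowest point leaving the tile on $f$ at time $t-1$. Its next tile $W$ is at time $t-1+\rho$, where $\rho$ is its rank in $W$. The point just below $b$ on entering $W$ has rank at least $\rho$, so it has been there since time $t-1$. Therefore $W$ is matched.

If $\rho=1$, this shows that $t$ is matched. If $\rho>1$, the point just above $b$ on entering $W$ has rank $\rho-1$, and has been there since time $t$. Just after time $t-1$ that position was held by a label of the previous tile of $b$. So these two matched points share a tile at time $t$, and again $t$ is matched.

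After a bounded number of steps, more than $2\sigma$ consecutive points are matched. Hence $\alpha=1$ and $\phi$ preserves each orbit. The sweep of $\Lambda$ is therefore periodic, and it agrees with our grid for many periods, so $\Lambda$ is a column system.

Scale so that $h$ has length one and $\beta=1$. The difference of the $x$-coordinates of two orbits counts their crossings in a period, so it is a bounded integer. The matching argument shows that these coordinates and the tiling determine $\Lambda$ up to an affine map. This leaves finitely many possibilities.
\end{proof}

We shall also need to know that a column system cannot be enlarged.

\begin{lemma}\label{maximal}
Let $\Lambda$ be a normalised column system. If $x(q)<0$ and $D(q,A)\subseteq D(\Lambda)$ then $q\in B$. Likewise, if $x(q)>0$ and $D(q,B)\subseteq D(\Lambda)$ then $q\in A$.
\end{lemma}

\begin{proof}
Suppose that $x(q)<0$ and $q\notin B$. We identify points with their dual lines and tiles with vertices. The line $q$ crosses every rising line downwards, at one of the times of $\Lambda$.

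First we show that these crossings are at vertices. If not, by Lemma~\ref{wait}, $q$ crosses a rising line $a$ at a time $t$ with $0<|t-T|<\rho$, where $a$ has rank $\rho$ in a vertex at time $T$. Then $q$ crosses the rising line of rank $\rho-1$ of this vertex strictly between $t$ and $T$. Repeating this down to rank one gives a contradiction.

Next, suppose that $q$ crosses a falling line $b$ downwards. Let the crossing be after the vertex $V^-$ of $b$, at time $T^-$, and not after its next vertex $V$, at time $T$, in which $b$ has rank $\rho$. If $q$ passes through $V$, choose $b$ in $V$ so that $\rho$ is minimal. Let $a^-$ be the rising line of greatest rank in $V^-$. The line $q$ crosses $a^-$ after $T^-$ and before it crosses $b$. This happens at a vertex, so by Lemma~\ref{wait} it happens no earlier than time $T-\rho+1$.

If $q$ misses $V$, then it goes on to cross the rising line of greatest rank in $V$ while that line is idle. If $q$ passes through $V$, then $\rho\geqslant2$, and the falling line of rank $\rho-1$ in $V$ is above $q$ before time $T$. So this line crosses $a^-$ later than $q$ does, while it is idle. Both are impossible.

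Thus $q$ crosses lines downwards only at vertices, where it crosses equally many upwards. Its position never decreases, which contradicts $x(q)<0$.
\end{proof}

\section{Some lemmas on conics and lines}

We use the following known results. By the Pl\"unnecke--Ruzsa inequalities \cite{TV}, if $|X|,|Y|\geqslant cL$ and $|X+Y|=O(L)$ in an abelian group, then every sum of boundedly many copies of $X$ and $Y$ has $O(L)$ elements.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(i)] {\rm (Elekes \cite{E1})} Let $X,Y\subset{\mathbb R}$ have $O(L)$ elements. If $cL$ lines each contain $cL$ points of $X\times Y$, then $c'L$ of the lines are concurrent or parallel, for some constant $c'>0$.
\item[(ii)] {\rm (Elekes, Nathanson and Ruzsa \cite{ENR})} If $f$ is strictly convex or concave on an interval containing the finite set $U$, then $|U+U|\,|f(U)+f(U)|\geqslant c|U|^{5/2}$.
\item[(iii)] {\rm (Freiman; see Lev and Smeliansky \cite{LS})} If $U,V\subset{\mathbb R}$ have $k$ elements each and $|U+V|\leqslant3k-4$, then they lie in arithmetic progressions with the same difference and at most $|U+V|-k+1$ terms.
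\end{enumerate}
\end{theorem}

Part (iii) is usually stated for integers. The real case reduces to this, since $|U+V|\geqslant3k-3$ if $U+V$ has affine dimension at least two over ${\mathbb Q}$, see \cite{Ruzsa}.

Let $L\to\infty$. A subset $U$ of a projective line is {\em small at} a pair of points if $|U\cdot U|=O(L)$ in a coordinate in which these points are $0$ and $\infty$. We allow the two points to coincide; we then put them at $\infty$ and require that $|U+U|=O(L)$.

Suppose that $X$ and $Y$ are sets of at least $cL$ points on distinct lines $\ell$ and $\ell'$, and that $|D(X,Y)|=O(L)$. In suitable coordinates, $D(X,Y)$ is a ratio set or a difference set. So $X$ is small at $\ell\cap\ell'$ and the point at infinity of $\ell$, and $D(X,Y)$ is small at the directions of $\ell$ and $\ell'$.

\begin{lemma}\label{small}
\begin{enumerate}
\item[(i)] A set which is small at two different pairs has $o(L)$ elements.
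\item[(ii)] Let $X$ and $Y$ be sets of at least $cL$ points on an irreducible conic $\Gamma$, with $|X\oplus Y|=O(L)$. If $q$ is neither on $\Gamma$ nor its centre, then $|D(q,X)\cap D(X,Y)|=o(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we have a set $U$ with a sumset of size $O(L)$ in one of the groups ${\mathbb R}$, ${\mathbb R}^*$, ${\mathbb R}/{\mathbb Z}$, and a map $f$ such that $f(U)$ has the same property. In additive coordinates, $f''$ is a rational function of bounded degree in $t$, $e^t$ or $e^{2\pi it}$. If $f$ is not affine in these coordinates, we split its domain into boundedly many intervals of convexity or concavity, and Theorem~\ref{known}(ii) gives $|U|=O(L^{4/5})$.

In (i), $f$ is a projective change of coordinate which does not match up the two pairs, so it is not affine. In (ii), let $q=(u,v)$. For the conic $(t,1/t)$, with complex coordinates for an ellipse, the direction from $q$ to the point $t$ corresponds to the group element $t(t-u)/(vt-1)$. This is a monomial only if $uv=1$ or $u=v=0$. For the parabola $(t,t^2)$ we get $(t^2-v)/(t-u)$, which is affine only if $v=u^2$.
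\end{proof}

\begin{lemma}\label{cover}
Let $X$ and $Y$ be sets of at least $cL$ points on distinct lines meeting at a point $o$. Suppose that $|Q|=O(L)$ and $|D(X,Y\cup Q)|=O(L)$. For every $\eta>0$, all but $\eta L$ points of $Q$ lie on boundedly many lines through $o$.
\end{lemma}

\begin{proof}
Let $\ell$ be the line containing $X$. By (\ref{proj}) and Theorem~\ref{known}(i), any $\eta L$ points of $Q\setminus\ell$ include $c'L$ points on a line. By Lemma~\ref{small}(i), applied to $X$, this line passes through $o$. Remove its points and repeat.
\end{proof}

\begin{lemma}\label{words}
Let $X\subseteq F\subset{\mathbb R}$, with $|F|\leqslant|X|+M$ and $M\geqslant1$. Let $G$ be a set of affine bijections which map $X$ into $F$. If $1\leqslant j\leqslant|X|/2M$, then at most $O(jM)$ translations are products of at most $j$ elements of $G\cup G^{-1}$.
\end{lemma}

\begin{proof}
Number $F$ in increasing order. An element of $G\cup G^{-1}$ is monotone and maps all but $M$ elements of $F$ into $F$. It takes the $i$-th element, if this is one of them, to within $O(M)$ places of $i$ or of $|F|-i$. So a product of $j$ such maps takes all but $jM$ elements to within $O(jM)$ places of these two positions. Some element of $F$ behaves in this way for at least half of the translations in question, and they take distinct values there.
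\end{proof}

\begin{lemma}\label{longline}
Let $X$ be a set of points on a line $\ell$ and let $Q$ be a set of $M$ points off $\ell$. Suppose that $M\to\infty$, that $M=o(|X|)$ and that $|D(X,Q)|\leqslant|X|+O(M)$. Then $Q$ is collinear, or its points are all at the same distance from $\ell$.
\end{lemma}

\begin{proof}
The $M$ maps (\ref{proj}) send $X$ into a set $F$ of size $|X|+O(M)$. We may assume that at least half of them are increasing. These send the first $M$ elements of $X$ into the first $O(M)$ elements of $F$, so Theorem~\ref{known}(i) applies. After affine changes of coordinates, our set $G$ of maps contains the identity, so that $X\subseteq F$. It also contains a set $H$ of $cM$ maps, which are all translations or all dilations about $0$ with positive ratio.

Suppose they are dilations. For any constant $C$, the first $CM$ elements of $X$ have a product of size $O(M)$ with $H$. So they form a set which is small at $0$ and $\infty$, with $L=M$, and the same goes for the last $CM$ elements. If $C$ is large, each $g\in G$ maps at least $M$ of the first $CM$ elements of $X$ into the first or last $O(M)$ elements of $X$. By Lemma~\ref{small}(i), $g(0)=0$. Hence $Q$ is collinear.

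Suppose they are translations, by the elements of $U$, and that some $g\in G$ has slope $\lambda\neq\pm1$. Let $U_j=U+\lambda U+\cdots+\lambda^{j-1}U$. Translation by an element of $U_j$ is a product of at most $3j$ elements of $G\cup G^{-1}$. So $|U_j|=O(jM)$, by Lemma~\ref{words}.

On the other hand, $U_{2j}=U_j+\lambda^jU_j$ has at least $\frac52|U_j|$ elements. Otherwise Theorem~\ref{known}(iii) would imply that $U_j$ and $\lambda^jU_j$ have the same least gap. The two bounds are incompatible when $j$ is a large fixed power of two. So all slopes are $\pm1$, which is the second alternative.
\end{proof}

\section{The main structure theorem}\label{mainsec}

In the next three lemmas, one for each case of Theorem~\ref{local}, we assume that at most $(1-\gamma)n$ points of $S$ are collinear, for some constant $\gamma>0$.

\begin{lemma}\label{typea}
If a typical good time $\tau_0$ satisfies {\rm (a)}, then Theorem~\ref{main}{\rm (i)} holds, with a polygon of at most $m$ vertices.
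\end{lemma}

\begin{proof}
Let $\Gamma^+$ be the conic $\Gamma$ together with its centre, if it has one. Suppose that $\tau+1$ is the first time after $\tau_0$ to which a regular point $q\notin\Gamma^+$ is attached, say one crossing downwards. Let $L=\min(\tau-\tau_0,\lfloor\gamma n/4\rfloor)$, so that $L\to\infty$, and let $I=[\tau-L,\tau]$.

A line meets $\Gamma^+$ in at most three points. So all but $o(L)$ times in $I$ belong to consecutive blocks of order one, two times apart. Let two such blocks move $a,a'$ upwards and $b,b'$ downwards. They have the directions $ab$ and $a'b'$. They share at most one point, so at least one of $ab'$ and $a'b$ has the direction of the time between them.

Hence all but $o(L)$ directions of $I$ lie in $D(A(I)\cap\Gamma,B(I)\cap\Gamma)$. By Lemma~\ref{window}, this set has $O(L)$ elements and contains all but $o(L)$ of the at least $cL$ directions in $D(q,A(I)\cap\Gamma)$. This contradicts Lemma~\ref{small}(ii).

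So $S'=S\cap\Gamma$ has $n-o(n)$ points, and it defines all but $o(n)$ of the directions of $S$. By Lemma~\ref{small}(ii) again, $S\subseteq\Gamma^+$.

For $p,p'\in S'$, the sets $p\oplus S'$ and $p'\oplus S'$ share $n-o(n)$ elements. So every element $d$ of the difference set $H$ of $S'$ satisfies $|S'\cap(S'\oplus d)|\geqslant n-o(n)$. It follows that $H$ is a subgroup, of order $n+o(n)$. Thus $\Gamma$ is an ellipse, and $S'$ lies in a coset of $H$, which is an affinely regular polygon. Only $o(n)$ vertices are missing from $S'$, so $S'$ defines all $|H|$ directions of the polygon.
\end{proof}

\begin{lemma}\label{typeb}
Let $\tau_0$ be typical and lie in the middle interval of a block of order $e$. Write $I_L=[\tau_0-L,\tau_0+L]$. Suppose that, for some $L\geqslant4e$ with $L\to\infty$, two non-parallel lines contain $cL$ points of $A(I_L)$ and $B(I_L)$ respectively. Then $S$ is contained in two lines.
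\end{lemma}

\begin{proof}
Claim 1. If $L=o(n)$, then the hypothesis holds for $2L$ with $c=1/100$.

Let $o$ be the intersection of the lines and put $A=A(I_{2L})$, $B=B(I_{2L})$. Then $|A|,|B|\geqslant2L-o(L)$ and $|D(A,B)|\leqslant4L+3$. By Lemma~\ref{cover}, all but $\eta L$ points of $A$ lie on lines through $o$ which each contain a positive proportion of $A$.

Suppose that seven lines through $o$ each contain a positive proportion of $B$. Pair each of the former lines with six of these which are distinct from it. By Lemma~\ref{small}(i), different unordered pairs of lines give sets of directions with $o(L)$ common elements. Each unordered pair arises at most twice. So $|D(A,B)|\geqslant3(|A|-\eta L)-o(L)$, which is a contradiction. By Lemma~\ref{cover}, all but $o(L)$ points of $B$ therefore lie on six lines through $o$, and the same holds for $A$.

Take a line with at least $L/4$ points of $A$ and a line with at least $L/4$ points of $B$. We are done unless they are the same line $\ell$. At least $2L$ times of $I_{2L}$ lie outside the middle interval of the block on $\ell$, since that interval either misses $\tau_0$ or has length $2e$. Any other block has at most one point on $\ell$. So at least $L-o(L)$ points of $A\cup B$ are off $\ell$, and another line through $o$ contains $L/20$ points of $A$ or of $B$. This proves the claim.

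Claim 2. There are two non-parallel lines which each contain $cn$ points of $S$.

This is clear unless $L=o(n)$. In that case take the largest $L'\leqslant\gamma n/10$ for which the hypothesis holds with $c=1/100$. By Claim 1, it exists and is not $o(n)$.

Now apply Lemma~\ref{cover} to the whole of $S$. Sets $X$ and $Y$ on two lines through $o$, neither containing $o$, satisfy $|D(X,Y)|\geqslant|X|+|Y|-2$. This is Kneser's theorem \cite{TV} in ${\mathbb R}^*$. If three lines through $o$ each contained a positive proportion of $S$, then summing over the pairs of lines would give $2(1-\eta)n-o(n)$ directions.

So all but $o(n)$ points of $S$ lie on two lines, in sets $X$ and $Y$, and $D(X,Y)$ contains all but $o(n)$ directions of $S$. If $q\in S$ is on neither line, then $D(q,X)$ and $D(X,Y)$ are small at different pairs. This contradicts Lemma~\ref{small}(i).
\end{proof}

\begin{lemma}\label{typec}
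If a typical good time $\tau_0$ satisfies {\rm (c)}, then $S$ is contained in three equally spaced parallel lines.
\end{lemma}

\begin{proof}
We may assume that the column system $\Lambda=A\cup B$ is normalised and does not depend on $n$. Let $\delta>0$ be a constant, small in terms of $\Lambda$. Constants implied by $O(\cdot)$ do not depend on $\delta$. We often use the following consequence of the pigeon-hole principle.

\smallskip
$(\dagger)$ If $j+1$ consecutive terms of an arithmetic progression lie in a union of $j$ cosets of a cyclic subgroup of ${\mathbb R}$, then all its terms do.
\smallskip

Let $V$ be the vertical block which straddles the middle and let $e$ be its order, with $e=0$ if there is none. For a time $\tau$ between the vertical directions on either side of $\tau_0$, let $s_\tau$ be its slope. Call $\tau$ a {\em $\Lambda$-time} if it is good and satisfies (c) with $\Lambda$.

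For $\Lambda$-times $\tau\leqslant\tau'$, let $E(\tau,\tau')$ count the times between them which are not $\Lambda$-times, together with the elements of $D(\Lambda)\cap[s_\tau,s_{\tau'}]$ which are not slopes of $\Lambda$-times. Choose a $\Lambda$-time $\tau_2\geqslant\tau_0$ maximising $\delta(\tau_2-\tau_0)-E(\tau_0,\tau_2)$. Then, for $\Lambda$-times $\tau\geqslant\tau_0$,
\begin{equation}\label{err}
E(\tau,\tau_2)\leqslant\delta(\tau_2-\tau)\ \text{ if }\tau\leqslant\tau_2,\qquad
E(\tau_2,\tau)\geqslant\delta(\tau-\tau_2)\ \text{ if }\tau\geqslant\tau_2.
\end{equation}
Every time at a bounded distance from $\tau_0$ is a $\Lambda$-time, so $\tau_2-\tau_0\to\infty$. Let
$$
L=\min(\tau_2-\tau_0,\lfloor\gamma n/4\rfloor),\qquad I=[\tau_2-L,\tau_2],\qquad J=[\tau_2-L,\tau_2+\delta L].
$$
Using the symmetries of $\Lambda$, we may assume that at time $\tau_2$ both the slope and the height of the middle barrier are $O(1)$. For $p=(x,y)\in\Lambda$, put $s(p)=y/x$, the slope at which its dual line has height zero.

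Claim 1. If $\tau\leqslant\tau_2$ is a $\Lambda$-time, then all but $O(E(\tau,\tau_2)+1)$ points $p\in\Lambda$ with $s_\tau\leqslant s(p)\leqslant0$ are regular points of $S$ attached to times in $[\tau,\tau_2]$.

Along a run of consecutive $\Lambda$-times the middle is a fixed barrier of $\Lambda$, so its height changes by $O(1)$. Between two runs it stays below the rising lines, and above the falling lines, which have just crossed it. So its height changes by at most a constant times one plus the change in slope. Hence its height is $O(E+1)$ throughout, and $O(E+1)$ lines of $\Lambda$ meet it outside the runs. This proves the claim.

By (\ref{err}), it follows that for $t\leqslant cL$ all but $O(\delta t+1)$ points $p\in\Lambda$ with $-t\leqslant s(p)\leqslant0$ lie in $A(I)\cup B(I)$.

Claim 2. If $q\in B(J)$, then every non-vertical direction in $D(q,A)$ lies in $D(\Lambda)$, and similarly for $A(J)$ and $B$. All these points lie on boundedly many vertical lines. Those which cross the middle before the vertical direction lie in a set $\Lambda^+$ consisting of boundedly many orbits.

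Let $\alpha$ be an orbit of $A$ with $x(\alpha)\neq x(q)$. This holds for every $\alpha$ if $q$ crosses before the vertical direction, because $q$ then changes order with points of $\alpha$. The slopes from $q$ to $\alpha$ form a progression with difference $1/|x(\alpha)-x(q)|$.

By Claim 1 and Lemma~\ref{window}, all but $O(\delta L)$ of some $cL$ consecutive terms are slopes of $\Lambda$-times in $I$. By $(\dagger)$, the progression lies in $D(\Lambda)$, and its difference is a rational multiple of $\beta$ with bounded denominator. The difference is also bounded, since these slopes lie in a range of length $O(L)$. This leaves boundedly many possibilities for $x(q)$ and for $y(q)$ modulo one, and proves the claim.

Consequently, a non-vertical block has only $O(1)$ points in $A(J)\cup B(J)$. Let $J'$ consist of the times in $J$ which precede both the next vertical direction and the interval of $V$ around it. All but $o(L)$ times in $J'$ are good. By Claim 2, away from the ends of $J'$ the good times satisfy (c), with a vertical column system $\Lambda'=A'\cup B'$ contained in $\Lambda^+$. Their slopes lie in $D(\Lambda^+,\Lambda^+)$, which has $O(1)$ elements in each unit interval.

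Claim 3. At such a time $\tau$, either $A'\subseteq A$ or $B'\subseteq B$. Moreover, $\Lambda'=\Lambda$ if $S$ defines all the slopes within distance $C$ of $s_\tau$ in the sets $D(\alpha,B)$ and $D(A,\alpha')$, where $\alpha$ runs over the orbits of $A$ which meet $A'$, and $\alpha'$ over the orbits of $B$ which meet $B'$.

By symmetry, assume that the mean $x$-coordinate of $\Lambda'$ is non-negative. Then $x>0$ on $A'$, so $A'\subseteq A$, by Claim 2, Lemma~\ref{maximal} and $(\dagger)$. Near $s_\tau$ the slopes of $S$ are exactly those of $\Lambda'$. So the further hypothesis and $(\dagger)$ give $D(A',B)\subseteq D(\Lambda')$. Lemma~\ref{maximal}, applied to $\Lambda'$, gives $B\subseteq B'$. In each system the two halves have the same number of points per unit height. Hence both inclusions are equalities.

Claim 4. All but $o(L)$ points $p\in\Lambda$ with $-cL\leqslant s(p)\leqslant0$ lie in $A(I)\cup B(I)$.

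The slope of the line joining $a\in A$ to $b\in B$ is a convex combination of $s(a)$ and $s(b)$, and it does not change when both points are translated. So a slope $s\in D(\Lambda)\cap[-cL,-C]$ arises from at least $c|s|$ disjoint pairs with $s(a),s(b)\in[2s,0]$. By Claim 1, one of these pairs lies in $S$. By Claim 3, all but $o(L)$ times with slopes in this range are $\Lambda$-times. Now apply Claim 1 again, with $E=o(L)$.

Claim 5. The next vertical direction, or the interval of $V$ around it, is reached within $o(L)$ times after $\tau_2$.

If not, $J'\setminus I$ has a positive proportion of $L$ times. Say that an orbit of $\Lambda$ {\em survives} if the number of its regular points attached to these times is not $o(L)$. By Claim 3, some orbit survives. Only $o(L)$ of the times have a system $\Lambda'$ whose rising part meets a non-surviving orbit of $A$, or whose falling part meets a non-surviving orbit of $B$.

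Let $\alpha\subseteq A$ survive, and let $p$ be one of its points attached to $J'\setminus I$. Points of an orbit cross the middle in order, so $s(p)\geqslant-O(1)$. Also $s(p)=O(\delta L)$, since by Lemma~\ref{window} only $O(\delta L)$ slopes from $p$ to $B(I)$ are positive. We can therefore choose $p$ with $\eta L\leqslant s(p)=O(\delta L)$, for a constant $\eta>0$.

By Claim 4, after decreasing $\eta$, the slopes from $p$ to $B\cap S$ include all but $o(L)$ elements of $D(\alpha,B)\cap[0,\eta L]$. The same applies to the surviving orbits of $B$. If $\eta$ is small, the times with slopes in $[0,\eta L]$ lie in $J'$, and by Claim 3 all but $o(L)$ of them are $\Lambda$-times.

Some orbit survives, so all but $o(L)$ elements of $D(\Lambda)\cap[0,\eta L]$ lie within $O(1)$ of the slope of a $\Lambda$-time, and hence are slopes of $S$. This gives a $\Lambda$-time $\tau\geqslant\tau_2+c\eta L$ with $E(\tau_2,\tau)=o(L)$, contradicting (\ref{err}).

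Define $\tau_1\leqslant\tau_0$ in the same way, with time reversed, and put $N=\tau_2-\tau_1$. By Claim 5 at both ends,
\begin{equation}\label{total}
m=N+2e+o(n).
\end{equation}
Since $2e\leqslant(1-\gamma)n$, we have $N\geqslant\gamma n-o(n)$. By symmetry, we may assume that $L\geqslant cn$, and that $x(V)\leqslant0$ if $e>0$.

Claim 6. After an affine map, $\Lambda=\{\pm1\}\times{\mathbb Z}$.

If all tiles of $\Lambda$ are cells, then no two rising lines cross and no two falling lines cross. So $A$ and $B$ each lie on one vertical line, and they are progressions with the same difference, as in Theorem~\ref{local}.

Otherwise $A$ has orbits with $0<x_1<x_2$. Take the last point of the second orbit in $A(I)$. The slopes from it to the points of the first orbit include $cL$ slopes greater than $s_{\tau_2}$. By Claim 5, $e\geqslant cL$.

Let $X$ consist of the $e-o(n)$ regular points which $V$ moves downwards. Let $Q$ consist of the last $M$ points of $A\cap A(I)$, where $M\to\infty$ is $o(n)$ but exceeds the error terms above. The directions $D(X,Q)$ occur between time $\tau_2-O(M)$ and the time of $V$, so there are $|X|+O(M)$ of them. The set $Q$ lies on one side of $V$ and has many points in each of two columns. This contradicts Lemma~\ref{longline}.

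We can now finish the proof. The non-vertical slopes defined by
$$
T=(\{\pm1\}\times{\mathbb Z})\cup(\{0\}\times\tfrac12{\mathbb Z})
$$
lie in $\frac12{\mathbb Z}$. By Ungar's theorem, $S$ defines at least $|S\cap T|-2$ such slopes.

Suppose that $e$ is not $o(n)$. By Claims 2 and 5, $1/(1-x(V))\in\frac12{\mathbb Z}$, so $x(V)$ is $-1$ or $0$. Let $Y=V\setminus T$. By (\ref{total}), $|S\cap T|+|Y|\geqslant n-\delta N-o(n)$. If $Y$ were not empty, then $D(Y,A\cap S)$ would consist of at least $|Y|+N/3$ slopes outside $\frac12{\mathbb Z}$, which is too many.

So in every case $|S\cap T|\geqslant n-\delta N-o(n)$, and $S$ defines at most $\delta N+o(n)$ slopes outside $\frac12{\mathbb Z}$. Each of $A\cap S$ and $B\cap S$ contains $N/10$ disjoint pairs of consecutive points. Therefore any point $(x,y)\in S$ with $x\neq\pm1$ has both $1/(1-x)$ and $1/(1+x)$ in $\frac12{\mathbb Z}$. This forces $x=0$.
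\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $n-M$ be the largest number of collinear points of $S$. If the theorem is false, there is a sequence of sets with $M/K\to\infty$ which satisfy neither (i) nor (ii). In particular $M\to\infty$ and $K=o(n)$.

If $M=o(n)$ then Lemma~\ref{longline} gives (ii). So we may assume that $M\geqslant\gamma n$.

If some typical time is good, then Theorem~\ref{local} and Lemmas~\ref{typea}, \ref{typeb} and \ref{typec} give (i) or (ii).

Otherwise only $o(n)$ times in a half-turn are good. Add these to the exceptional times, and choose a time $\tau_0$ which is typical for the enlarged set. It lies in the middle interval $(T-e,T+e]$ of a large block $V$. Let $L=\min(e,\lfloor\gamma n/5\rfloor)$ and $I=[T+e-L,T+e+L]$.

The set $A(I)$ contains $L-o(L)$ points of $V$. The set $B(I)$ contains $L/2-o(L)$ points off the line of $V$, which belong to $o(L)$ later large blocks. By Lemma~\ref{window} and Theorem~\ref{known}(i), $cL$ of the latter points are collinear. Their line must be the line of one of those blocks, so it is not parallel to $V$. Lemma~\ref{typeb}, applied to $[\tau_0-4e,\tau_0+4e]$, gives (ii).
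\end{proof}

\section{The detailed structure theorem}

It remains to analyse case (iii) of Theorem~\ref{main} when $K$ is small.

\begin{proof}[Proof of Theorem~\ref{detailed}]
By Theorem~\ref{main}, we may assume that $S$ consists of a set $X$ on the $y$-axis and $O(K)$ further points. Their maps (\ref{proj}) send $X$ into a set $F$ of size $|X|+O(K)$. Compose them with the inverse of one of them, so that our set $G$ of maps contains the identity and $X\subseteq F$.

If all the maps have slope $\pm1$, or if they have a common fixed point, then (ii) holds. Otherwise some $g\in G$ has slope $\lambda\neq\pm1$, and some $g'\in G$ moves the fixed point of $g$. The commutator of $g$ and $g'$ is a translation by some $t\neq0$.

For each $P\subseteq\{0,\ldots,j-1\}$, the translation by
$$
t\sum_{i\in P}\lambda^{2i}
$$
is a product of $O(j)$ elements of $G\cup G^{-1}$, by Horner's rule. Any $j$ distinct positive numbers have more than $j^2/2$ distinct subset sums, since adjoining the largest of them creates at least $j$ new sums. So Lemma~\ref{words} gives $j^2=O(jK)$, provided that $jK$ is at most a small constant times $n$. Taking $j$ to be a large constant times $K$, we obtain a contradiction whenever $K\leqslant c\sqrt n$.
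\end{proof}

\end{document}
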